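\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ddc}{dd^c}
\newcommand{\al}{\alpha}
\newcommand{\Ga}{\Gamma}
\newcommand{\tGa}{\widetilde{\Gamma}}
\newcommand{\vep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Ric}{\operatorname{Ric}}

\title[CscK metrics on weighted blow-ups of one point]{Constant scalar curvature K\"ahler metrics on weighted blow-ups of projective manifolds at one point}
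\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every projective manifold of dimension at least two, stable or not, acquires a constant scalar curvature K\"ahler (cscK) metric after one weighted blow-up at an arbitrary point. The blow-up also has a smooth cscK resolution. In particular, every ample class contains a cscK metric with a single, arbitrarily weak, logarithmic pole. It follows that every non-compact quasi-projective manifold has a smooth cscK compactification, and that every singular projective variety has a cscK resolution which is an isomorphism over the smooth locus.
\end{abstract}

\maketitle

\section{Introduction}

A polarized manifold $(X,L)$ need not carry a K\"ahler metric of constant scalar curvature (a \emph{cscK metric}) in the class $L$. By the recent solutions of the uniform Yau--Tian--Donaldson conjecture \cite{BJ,DZ,Tr}, existence is equivalent to a uniform form of K-stability. This condition can fail because of a single subvariety \cite{RT}. It is natural to ask how existence is affected by blowing up, and how much of an unstable manifold has to be changed to make it cscK.

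The first question is well understood when the exceptional divisor is small. Arezzo and Pacard \cite{AP06} showed that point blow-ups of a cscK manifold without holomorphic vector fields are again cscK. Vector fields lead to a finite dimensional obstruction, which was studied in \cite{APS11,Sz12}. For one point in dimension at least three, Sz\'ekelyhidi \cite{Sz15} identified this obstruction with K-stability. Datar \cite{Dat} computed the first terms of its expansion on surfaces, and Dervan and Sektnan \cite{DS} settled the one point problem in all dimensions. Boucksom, Jonsson and Trusiani \cite{BJT} treated a large class of resolutions of singularities by variational methods. All these results are perturbative, and they require the original variety to be at least semistable.

The second question lies behind a folklore problem, usually attributed to Donaldson, which asks whether any K\"ahler manifold becomes cscK after enough points are blown up (see \cite{DS,SD}). The closest earlier result to ours is due to Sj\"ostr\"om Dyrefelt \cite{SD}. He proved that a projective manifold becomes cscK after blowing up the base locus of a sufficiently positive Lefschetz pencil. This centre has codimension two and high degree. On a surface it is a large finite set, and in higher dimensions it meets every subvariety of dimension at least two.

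We show that in every dimension it is enough to modify the manifold at \emph{one point}, and that the point is arbitrary. In particular it may lie far from every destabilizing subvariety.

\begin{thm}\label{main}
Let $X$ be a projective manifold of dimension $n\geq 2$, and let $L$ be an ample $\RR$-divisor class. There is a number $s_0<0$, depending only on $X$ and $L$, with the following property. For every $p\in X$, $s\leq s_0$ and $\vep>0$, there are
\begin{itemize}
\item a composition $\pi:Y\to X$ of blow-ups along smooth centres, all lying over $p$, and
\item an effective $\RR$-divisor $N$ supported on $\pi^{-1}(p)$, with $(\pi^*L-N)^n>L^n-\vep$,
\end{itemize}
such that $\pi^*L-N$ contains a K\"ahler metric of constant scalar curvature $s$.

On $X$ this metric defines a closed positive current in the class $L$. It is a smooth cscK metric on $X\setminus\{p\}$, and it has a logarithmic pole at $p$ with Lelong number less than $\vep$.
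\end{thm}

The manifold $Y$ is a resolution of a weighted blow-up of $X$. If cyclic quotient singularities are allowed, the Picard number only has to increase by one.

\begin{thm}\label{orbifold}
Let $X$ be a projective manifold of dimension $n\geq2$, let $L$ be an ample line bundle, and let $p\in X$. There are a weighted blow-up $\pi_0:Y_0\to X$ at $p$, with exceptional divisor $E$, and a rational number $e>0$, such that $\pi_0^*L-eE$ contains an orbifold cscK metric.
\end{thm}

Since $p$ is arbitrary, it can be placed at infinity or over a singular point.

\begin{cor}\label{compactification}
Let $Z$ be an irreducible projective variety, and let $U\subsetneq Z$ be a non-empty smooth Zariski open set. There are a projective manifold $Y$ carrying a cscK metric and a birational morphism $Y\to Z$, which is an isomorphism over $U$, such that $Y\setminus U$ is a simple normal crossing divisor. In particular:
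\begin{enumerate}
\item every non-compact quasi-projective manifold has a cscK compactification with simple normal crossing boundary;
\item every singular projective variety has a cscK resolution which is an isomorphism over the smooth locus.
\end{enumerate}
\end{cor}

In contrast with \cite{AP06,BJT}, nothing is assumed here about the singularities or the stability of $Z$.

\begin{remark}
The number of blow-ups in Theorem \ref{main} cannot be bounded in terms of $n$. The unipotent radical of the automorphism group of the Hirzebruch surface $\mathbb{F}_m$, $m\geq1$, has dimension $m+1$. After $j\leq m/2$ point blow-ups, a subgroup of it of positive dimension still acts. The Matsushima--Lichnerowicz theorem then excludes cscK metrics in every class.

Our proof uses an ample divisor in an essential way, and we do not know whether Theorem \ref{main} holds for non-projective K\"ahler manifolds. Also, when $n\geq3$ the centres lying over $p$ may have positive dimension. We make no claim about ordinary blow-ups at distinct points.
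\end{remark}

\subsection{Overview of the proof}
By the theorem of Chen and Cheng \cite{CC}, it is enough to prove that the Mabuchi energy is coercive. The starting point is that a smooth divisor $\Ga$ of high degree $d$ stabilizes any polarized manifold when it is used as a boundary. This was exploited for cone metrics by Aoi, Hashimoto and Zheng \cite{AHZ}. We reproduce the effect of such a boundary by a blow-up at a single point $p\in\Ga$.

The blow-up has weights $(k,b,\dots,b,1)$, where the first coordinate is an equation of $\Ga$ and $k$ is very large. We choose a class $\al=\pi^*L-N$ which removes almost all of the volume of $\Ga$, and almost none of the volume of $X$. This is possible for the same reason that Okounkov bodies of complete intersection flags are simplices \cite{AKL,WN}. The average scalar curvature of $\al$ is then close to $-nd$.

We use the entropy term of the Mabuchi energy to pass to a log canonical pair. What remains is an inequality between energy functionals. On $X$ it would be the classical inequality $I-J\geq J/n$. On $Y$ the class $\al$ is far from $\pi^*L$ along the strict transform $\tGa$, and the classical argument breaks down. The main step, Proposition \ref{key}, shows that the defect is bounded by small multiples of the total energy and of the energy of the restriction to $\tGa$. The latter is exactly the term gained from the entropy. To prove this, we compare a potential on $Y$ with two envelopes on $X$, which are constructed in Section \ref{sec:env}.

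\subsection{Notations}
We put $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$ and $\omega_u=\omega+\ddc u$. The Ricci form $\Ric\omega=-\ddc\log\omega^n$ represents $c_1$, and the scalar curvature is $n\Ric\omega\wedge\omega^{n-1}/\omega^n$. Divisors and their classes are denoted by the same letter, and $[D]$ is the current of integration along $D$. On an orbifold, smoothness and normal crossings refer to orbifold charts. The letter $c$ denotes positive constants depending only on $n$. The letter $C$ denotes constants that may depend on all the geometric data, but not on the potential being estimated.

\section{Preliminaries}

\subsection{Energy functionals}
Let $\omega$ be a K\"ahler form on a compact orbifold of dimension $n$. Let $T$ be a closed real current of bidimension $(m,m)$. For functions $u_0,\dots,u_m$ that are smooth near the support of $T$, we use the standard energy pairing
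$$
\langle u_0,\dots,u_m\rangle_T=\sum_{j=0}^m\int(-u_j)\,\omega_{u_0}\wedge\dots\wedge\omega_{u_{j-1}}\wedge\omega^{m-j}\wedge T,
$$
and we set
$$
\sE_T(u)=\langle u,\dots,u\rangle_T=\sum_{j=0}^m\int(-u)\,\omega_u^j\wedge\omega^{m-j}\wedge T.
$$
We write $\sE(u)$ when $T=1$, and we write $\sE^\Omega_T$ when the reference form is $\Omega$ instead of $\omega$. Both expressions are linear in $T$. We call $u$ \emph{admissible} if near the support of $T$ it is smooth, $u\leq0$ and $\omega_u\geq0$. The sign is chosen so that energies of admissible functions are non-negative when $T$ is positive.

\begin{lem}\label{energy}
The pairing has the following properties.
\begin{enumerate}
\item[(a)] It is symmetric, and
$$
\langle u_0,u_1,\dots,u_m\rangle_T=\langle 0,u_1,\dots,u_m\rangle_T+\int(-u_0)\,\omega_{u_1}\wedge\dots\wedge\omega_{u_m}\wedge T.
$$
\item[(b)] Suppose that $T$ is positive. On admissible functions, the pairing is non-negative and decreasing in each argument, and $\sE_T$ is convex. Moreover,
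$$
\langle u,\dots,u,v,\dots,v\rangle_T\leq2^m\big(\sE_T(u)+\sE_T(v)\big),
$$
and $\sE_{\omega\wedge T}(u)\leq\sE_T(u)$ if $m\geq 1$.
\item[(c)] Suppose that $m\geq1$, and either that $g$ is smooth, or that $T$ is smooth and $g$ is integrable. Then
$$
\langle u_1,\dots,u_m\rangle_{\ddc g\wedge T}=\int(-g)\,\big(\omega_{u_1}\wedge\dots\wedge\omega_{u_m}-\omega^m\big)\wedge T.
$$
If $g$ is smooth and $T$ is positive, this is bounded independently of the admissible functions $u_j$.
\item[(d)] If $\rho$ is smooth and $\Omega=\omega_\rho$ near the support of $T$, then $\sE_T(\vp+\rho)=\sE^\Omega_T(\vp)+\sE_T(\rho)$.
\item[(e)] If $u$ is admissible on the whole space, then
$$
\sE_\omega(u)\leq\frac{n-1}{n}\,\sE(u)+\int(-u)\,\omega^n.
$$
\end{enumerate}
\end{lem}

\begin{proof}
By Stokes' theorem, the pairing is unchanged when two adjacent arguments are exchanged. Moving $u_0$ to the last place gives the formula in (a). In particular the pairing is affine in each argument. Changing the arguments one at a time gives
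$$
\sE_T(u)-\sE_T(v)=\sum_{j=0}^m\int(v-u)\,\omega_u^j\wedge\omega_v^{m-j}\wedge T,
$$
which implies (d).

In (b), non-negativity and the last inequality are clear from the definitions, and monotonicity follows from (a). For $m\geq1$, the second derivative of $\sE_T$ at $u$ in the direction $h$ is
$$
m(m+1)\int dh\wedge d^ch\wedge\omega_u^{m-1}\wedge T\geq0,
$$
while for $m=0$ the functional is linear. So $\sE_T$ is convex. Expanding $\sE_T(\frac{u+v}{2})$ shows that each mixed term is at most $2^{m+1}\sE_T(\frac{u+v}2)$. Convexity then gives the stated bound.

For (c), move $\ddc$ from $g$ to $u_j$ in the term containing the factor $-u_j$. The resulting sum telescopes. If $T$ is positive and the $u_j$ are admissible, the two measures in the formula are positive, and both have mass $\int\omega^m\wedge T$.

For (e), let $a_j=\int(-u)\,\omega_u^j\wedge\omega^{n-j}$. Then
$$
a_{j+1}-a_j=\int du\wedge d^cu\wedge\omega_u^j\wedge\omega^{n-1-j}\geq0.
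$$
Hence $a_1+\dots+a_{n-1}\leq\frac{n-1}{n}(a_1+\dots+a_n)$, and (e) follows since $a_0\geq0$.
\end{proof}

\subsection{The Mabuchi energy}
Let $\Omega$ be a K\"ahler form in a class $\al$ on a compact orbifold $Y$. Put
$$
\sH=\{\vp\in C^\infty(Y)\ :\ \Omega_\vp>0,\ \sup\vp=0\},\qquad \kappa(\al)=\frac{K_Y\cdot\al^{n-1}}{\al^n}.
$$
The average scalar curvature of $\al$ is $-n\kappa(\al)$. In our notation, the Chen--Tian formula \cite{Ch00} for the Mabuchi energy reads
\begin{equation}\label{mabuchi}
\sM(\vp)=\int_Y\log\frac{\Omega_\vp^n}{\Omega^n}\,\Omega_\vp^n+\sE^\Omega_{\Ric\Omega}(\vp)+\frac{n\,\kappa(\al)}{n+1}\,\sE^\Omega(\vp).
\end{equation}
We say that $\sM$ is \emph{coercive} if $\sM\geq a\,\sE^\Omega-C$ on $\sH$ for some $a>0$. On $\sH$ we have $\sE^\Omega\geq(n+1)\al^nJ$, where $J$ is Aubin's functional. So this implies coercivity in the usual sense.

\begin{thm}[\cite{CC,He}]\label{existence}
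Suppose that $\sM$ is coercive. Then $\al$ contains a cscK metric in each of the following cases.
\begin{enumerate}
\item $Y$ is a manifold.
\item $Y$ is an orbifold, and a positive multiple of $\al$ is the class of an orbifold line bundle on whose fibres all isotropy groups act faithfully.
\end{enumerate}
\end{thm}

The first case is the theorem of Chen and Cheng. In the second case, the unit circle bundle is a smooth quasi-regular Sasaki manifold whose transverse K\"ahler geometry is that of $Y$. The statement then follows from \cite[Theorem 1]{He}, by which properness of the K-energy gives a Sasaki metric of constant scalar curvature. The second case is used only for Theorem \ref{orbifold}.

\subsection{A K\"ahler class on the blow-up}
We fix constants depending only on $n$ by
$$
\delta=\frac1{8n(n+1)},\qquad\theta_0=\Big(1-\frac\delta3\Big)^{\frac1{n-1}},\qquad\theta_1=\frac{1+\theta_0}2,\qquad t=\frac{1-\theta_1}2.
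$$
The following definition lists everything that the estimates will use.

\begin{defn}\label{model}
Let $d\geq1$ and $0<r\leq\frac14$. Let $\pi:Y\to X$ be a birational morphism which is an isomorphism over $X\setminus\{p\}$, where $Y$ is a projective manifold or a weighted blow-up of $X$. Let $N$ be an effective $\RR$-divisor with support $\pi^{-1}(p)$, and put $\al=\pi^*L-N$. We call $(Y,N)$ a \emph{$(d,r)$-model} if there is a reduced divisor $B$ on $X$, with a smooth ample component $\Ga$ through $p$, such that:
\begin{enumerate}
\item[(M1)] the reduced preimage $B_Y$ of $B$ has normal crossings, and $K_Y+B_Y=\pi^*(K_X+B)$;
\item[(M2)] the classes $L-\frac1d\Ga$ and $(1+\delta)dL-(K_X+B)$ are ample;
\item[(M3)] the class $\al-t\,\pi^*L$ is ample;
\item[(M4)] the divisor $\frac rd\,\pi^*\Ga-N$ is effective, and its support is $\pi^{-1}(\Ga)$;
\item[(M5)] $\kappa(\al)>(1-\delta)d$.
\end{enumerate}
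\end{defn}

We now construct such models. First approximate $L$ by a rational class and multiply by a positive integer. We may then assume that there is a very ample divisor $A$ such that
\begin{equation}\label{A}
L-A\ \text{ is ample},\qquad A^n>\Big(1-\frac\delta3\Big)L^n.
\end{equation}
This rescaling of $L$ does not affect the statements in the introduction.

Let $H_n$ be any smooth irreducible hypersurface through $p$, for instance a general member of $|A|$ through $p$. Choose general members $H_2,\dots,H_{n-1}\in|A|$ and $\Ga=H_1\in|dA|$ passing through $p$. By Bertini's theorem, $B=H_1+\dots+H_n$ has simple normal crossings. Hence local equations $z_i$ of the $H_i$ are coordinates at $p$. The curve $\Sigma=H_1\cap\dots\cap H_{n-1}$ is smooth, and it is connected because it is a complete intersection of ample divisors. Its degree is
$$
b:=A\cdot\Sigma=dA^n.
$$

Let $\pi_0:Y_0\to X$ be the weighted blow-up at $p$ in the coordinates $z_i$, with weights
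$$
(m_1,\dots,m_n)=(k,b,\dots,b,1).
$$
For $n=2$ the weights are $(k,1)$. The space $Y_0$ is a projective orbifold with no isotropy in codimension one. Its isotropy groups are cyclic, with orders dividing $k$ or $b$. If $E$ is the exceptional divisor, these groups act faithfully on the fibres of $\sO(-E)$, and $-E$ is $\pi_0$-ample. Denoting strict transforms by a tilde, we have the standard formulas
\begin{equation}\label{toric}
\begin{gathered}
\pi_0^*H_i=\widetilde H_i+m_iE,\qquad K_{Y_0}=\pi_0^*K_X+\Big(\sum_i m_i-1\Big)E,\\
(-E)^{n-1}\cdot E=\frac1{m_1\cdots m_n}=\frac{1}{kb^{n-2}}.
\end{gathered}
\end{equation}

\begin{lem}\label{nef}
If $k\geq bd$, then $\pi_0^*A-xE$ is ample for $0<x<b$.
\end{lem}

\begin{proof}
The class is ample for small $x>0$, so it is enough to show that $\Lambda=\pi_0^*A-bE$ is nef. Let $R$ be an irreducible curve. If $R\subset E$, then $\Lambda\cdot R>0$. Otherwise $E\cdot R\geq0$, and we use
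$$
\Lambda\equiv\tfrac1d\widetilde H_1+\big(\tfrac kd-b\big)E,\qquad\Lambda\equiv\widetilde H_i\quad(2\leq i\leq n-1).
$$
These give $\Lambda\cdot R\geq0$ unless $R$ lies in all of $\widetilde H_1,\dots,\widetilde H_{n-1}$, that is, unless $R=\widetilde\Sigma$.

Since $m_n=1$, there is a smooth chart of $Y_0$ in which $z_n=y_n$ and $z_i=y_iy_n^{m_i}$ for $i<n$. In this chart $\widetilde\Sigma$ is the $y_n$-axis and $E=\{y_n=0\}$. Thus $E\cdot\widetilde\Sigma=1$ and $\Lambda\cdot\widetilde\Sigma=b-b=0$.
\end{proof}

For $\theta\in[\theta_0,\theta_1]$, put $\al_\theta=\pi_0^*L-\theta bE$. By \eqref{toric},
\begin{equation}\label{numbers}
\begin{aligned}
\al_\theta^n&=L^n-\frac{\theta^nb^2}{k},\\
K_{Y_0}\cdot\al_\theta^{n-1}&=K_X\cdot L^{n-1}+\theta^{n-1}dA^n\Big(1+\frac{(n-2)b}{k}\Big).
\end{aligned}
\end{equation}
As $k\to\infty$ the loss of volume tends to zero, while the gain in canonical degree does not.

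\begin{prop}\label{models exist}
There is a $d_0$, depending only on $X$, $L$, $A$ and the class of $H_n$, such that the following holds for all integers $d\geq d_0$, all $0<r\leq\frac14$ and all integers $k>bd/r$.
\begin{enumerate}
\item For every $\theta\in[\theta_0,\theta_1]$, the pair $(Y_0,\theta bE)$ is a $(d,r)$-model.
\item There is a composition $\pi:Y\to X$ of blow-ups along smooth centres over $p$, toric in the coordinates $z_i$, which factors through a morphism $\mu:Y\to Y_0$. There is also an effective $\mu$-exceptional divisor $F$ such that, for all small $\eta>0$ and all $\theta\in[\theta_0,\theta_1]$, the pair $(Y,\theta b\,\mu^*E+\eta F)$ is a $(d,r)$-model.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Near $E$, the components of $B_{Y_0}$ are coordinate hyperplanes in the orbifold charts. So (M1) follows from \eqref{toric}. We have $L-\frac1d\Ga\equiv L-A$ and
$$
(1+\delta)dL-(K_X+B)\equiv d(L-A)+\big(\delta dL-K_X-(n-2)A-H_n\big),
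$$
which gives (M2) for large $d$. Next,
$$
\al_\theta-t\,\pi_0^*L=(1-t)\Big(\pi_0^*(L-A)+\pi_0^*A-\frac{\theta b}{1-t}E\Big).
$$
Since $\theta\leq1-2t$, Lemma \ref{nef} gives (M3). Condition (M4) holds because $rk/d>b>\theta b$. Finally, \eqref{A} gives $\theta^{n-1}A^n>(1-\frac{2\delta}3)L^n$. Since $0<\al_\theta^n\leq L^n$, formula \eqref{numbers} gives (M5) as soon as $\frac\delta3 dL^n>|K_X\cdot L^{n-1}|$.

(2) The space $Y_0$ is the normalized blow-up of the ideal generated by the $z_i^{kb/m_i}$. Apply functorial principalization \cite[Chapter 3]{Kol} to this monomial ideal on $\CC^n$. The centres are smooth and lie over the origin. By functoriality they are invariant under the torus. Transplanting this sequence of blow-ups to $X$ gives $\pi$ and $\mu$. The form $\bigwedge_i dz_i/z_i$ has a simple pole along every toric divisor, so (M1) holds on $Y$. Condition (M2) is unchanged.

Since $Y_0$ is $\QQ$-factorial, there is an effective $\mu$-exceptional divisor $F$ such that $-F$ is $\mu$-ample \cite[Lemma 2.62]{KM}. For small $\eta$, condition (M3) then holds at $\theta_0$ and $\theta_1$, and by convexity it holds in between. The divisor $\mu^*(\frac rd\pi_0^*\Ga-\theta_1bE)$ is effective with support $\pi^{-1}(\Ga)$, and this set contains $F$. This gives (M4) for small $\eta$. By the projection formula, as $\eta\to0$ the numbers
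$$
(\mu^*\al_\theta-\eta F)^n\qquad\text{and}\qquad K_Y\cdot(\mu^*\al_\theta-\eta F)^{n-1}
$$
converge to those in \eqref{numbers}, uniformly in $\theta$. This gives (M5).
\end{proof}

\section{Analysis of envelopes}\label{sec:env}

In this section and the next, we fix a $(d,r)$-model $(Y,N)$. We identify $Y\setminus\pi^{-1}(p)$ with $X\setminus\{p\}$.

\subsection{Reference forms}
By (M2), we can choose a K\"ahler form $\omega=\omega'+\gamma$ in $L$, where $\omega'$ and $\gamma$ are K\"ahler forms in $\frac1d\Ga$ and $L-\frac1d\Ga$. Let $s_\Ga$ be a defining section of $\Ga$. For a suitable Hermitian metric, the function $\sigma=\frac1d\log|s_\Ga|^2$ satisfies
\begin{equation}\label{sigma}
\sigma\leq0,\qquad\omega_\sigma=\tfrac1d[\Ga]+\gamma,\qquad0\leq\gamma\leq\omega.
\end{equation}
By (M3), there is a K\"ahler form $\Omega\in\al$ with
\begin{equation}\label{Omega}
\Omega\geq t\,\pi^*\omega.
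\end{equation}
Let $\rho$ be a function on $Y$, with logarithmic poles along $N$ and smooth elsewhere, such that $\pi^*\omega+\ddc\rho=\Omega+[N]$. Then $r\sigma-\rho$ has logarithmic poles along the divisor in (M4). Therefore, on $X\setminus\Ga$,
\begin{equation}\label{thin}
\rho\geq r\sigma-C,\qquad\text{and}\qquad\rho-r\sigma\to+\infty\ \text{ near }\Ga.
\end{equation}

For a function $f$ which is continuous on $X\setminus\Ga$ and bounded below, let $P(f)$ be the supremum of all $\omega$-plurisubharmonic ($\omega$-psh) functions on $X$ that are at most $f$ on $X\setminus\Ga$. These functions are uniformly bounded above on an open set, and hence on $X$. Subtracting a constant from $\rho$, we may therefore assume that
\begin{equation}\label{normalization}
\rho\leq0,\qquad P\Big(\frac{\rho-a\sigma}{1-a}\Big)\leq0\quad\text{for }a\in\{r,\tfrac12\}.
\end{equation}

Given $\vp\in\sH$, we put
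$$
u=\vp+\rho.
$$
On $X\setminus\{p\}$ this function is smooth and non-positive, and $\omega_u=\Omega_\vp$. It thus extends to an $\omega$-psh function on $X$, with a pole at $p$.

\subsection{Two comparison potentials}
We will use the regularity theorem for envelopes in K\"ahler classes \cite{Ber,Tos}. It states that if $f$ is smooth on $X$, then $P(f)$ is an $\omega$-psh function of class $C^{1,1}$, and $\omega_{P(f)}^n$ is carried by the contact set $\{P(f)=f\}$. Almost everywhere on that set we have $\omega_{P(f)}=\omega_f$.

The next proposition removes the pole of $u$ while keeping control of the energy. The proof of \eqref{v energy} is a one-sided version of the differentiation argument of Berman and Boucksom \cite{BB}.

\begin{prop}\label{envelopes}
For every $\vp\in\sH$ there are smooth $\omega$-psh functions $v,w\leq0$ on $X$ such that
\begin{gather}
(1-r)v+r\sigma\leq u,\label{upper}\\
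(1-r)v\geq(1-2r)u+rw,\label{lower}\\
\sE(v)\leq(1-r)^{-n-1}\sE^\Omega(\vp)+C,\qquad\sE(w)\leq2^{n+1}\sE^\Omega(\vp)+C,\label{v energy}\\
\int_X(-\sigma)\,\omega_w^n\leq2^{n+2}\sE^\Omega(\vp)+C.\label{w sigma}
\end{gather}
\end{prop}

\begin{proof}
For $a\in\{r,\frac12\}$ and $\tau\in[0,1]$, put
$$
f_{a,\tau}=\frac{\tau\vp+\rho-a\sigma}{1-a},\qquad\psi_{a,\tau}=P(f_{a,\tau}).
$$
Since $\vp\leq0$, \eqref{normalization} gives $\psi_{a,\tau}\leq0$. By \eqref{thin}, we have $f_{a,\tau}>1$ near $\Ga$. Let $\zeta$ be a cut-off function supported in this neighbourhood and equal to one near $\Ga$. The function $(1-\zeta)f_{a,\tau}+\zeta$ is smooth on $X$, is at most $f_{a,\tau}$, and is at least one on the support of $\zeta$. So it has the same envelope as $f_{a,\tau}$, and its contact set $K_{a,\tau}$ avoids the support of $\zeta$.

Away from $\Ga$ we have
$$
\omega+\ddc f_{a,\tau}=\frac{\Omega_{\tau\vp}-a\gamma}{1-a}\leq\frac{\Omega_{\tau\vp}}{1-a}.
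$$
The regularity theorem now shows that $\psi_{a,\tau}$ is of class $C^{1,1}$, that it equals $f_{a,\tau}$ on $K_{a,\tau}$, and that
\begin{equation}\label{MA}
\omega_{\psi_{a,\tau}}^n\leq(1-a)^{-n}\,\mathbf 1_{K_{a,\tau}}\,\Omega_{\tau\vp}^n.
\end{equation}
We first prove the proposition with $\psi_{r,1}$ and $\psi_{1/2,1}$ in place of $v$ and $w$. Smoothness is arranged at the end.

\emph{The pointwise bounds.} Inequality \eqref{upper} says that $\psi_{r,1}\leq f_{r,1}$. Since $\psi_{1/2,1}\leq2u-\sigma$, we have
$$
\frac{(1-2r)u+r\psi_{1/2,1}}{1-r}\leq\frac{u-r\sigma}{1-r}=f_{r,1}.
$$
The left side is a convex combination of $\omega$-psh functions, so it is at most $\psi_{r,1}$. This is \eqref{lower}.

\emph{The energy bounds.} Fix $a$ and drop it from the notation. The functional $\sE$ extends by uniform approximation to continuous $\omega$-psh functions, and so does the inequality expressing its convexity. For $\tau'<\tau$, this inequality reads
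$$
\sE(\psi_\tau)-\sE(\psi_{\tau'})\leq(n+1)\int_X(\psi_{\tau'}-\psi_\tau)\,\omega_{\psi_\tau}^n.
$$
On $K_\tau$ we have
$$
\psi_{\tau'}-\psi_\tau\leq f_{\tau'}-f_\tau=\frac{(\tau-\tau')(-\vp)}{1-a}.
$$
Together with \eqref{MA}, this gives
$$
\sE(\psi_\tau)-\sE(\psi_{\tau'})\leq\frac{(n+1)(\tau-\tau')}{(1-a)^{n+1}}\int_Y(-\vp)\,\Omega_{\tau\vp}^n.
$$
Sum over a partition of $[0,1]$, and let its mesh tend to zero. Since $\frac{d}{d\tau}\sE^\Omega(\tau\vp)=(n+1)\int_Y(-\vp)\,\Omega^n_{\tau\vp}$, we obtain
$$
\sE(\psi_1)\leq\sE(\psi_0)+(1-a)^{-n-1}\sE^\Omega(\vp).
$$
The function $\psi_0$ does not depend on $\vp$, so \eqref{v energy} follows.

\emph{The integral of $\sigma$.} On $K_{1/2,1}$ we have $2(\vp+\rho)-\sigma=\psi_{1/2,1}\leq0$. By \eqref{thin}, this implies $(1-2r)(-\sigma)\leq-2\vp+C$. Since $r\leq\frac14$, it follows that $-\sigma\leq-4\vp+C$ on $K_{1/2,1}$. By \eqref{MA},
$$
\int_X(-\sigma)\,\omega_{\psi_{1/2,1}}^n\leq2^{n+2}\int_Y(-\vp)\,\Omega_\vp^n+C\leq2^{n+2}\sE^\Omega(\vp)+C.
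$$

\emph{Smoothing.} Every $\omega$-psh function is a decreasing limit of smooth ones \cite{BK}, and the convergence is uniform if the limit is continuous. So we can choose smooth $\omega$-psh functions $v$ and $w$ with
$$
\psi_{r,1}-1\leq v\leq\psi_{r,1},\qquad\psi_{1/2,1}-\tfrac1r-1\leq w\leq\psi_{1/2,1}-\tfrac1r.
$$
Then \eqref{upper} and \eqref{lower} still hold, and the energies change by at most $C$. Write $\psi=\psi_{1/2,1}$. For any smooth $\omega$-psh function $g$, integration by parts gives
\begin{align*}
\Big|\int_Xg\,(\omega_w^n-\omega_\psi^n)\Big|&=\Big|\sum_{j=0}^{n-1}\int_X(w-\psi)(\omega_g-\omega)\wedge\omega_w^j\wedge\omega_\psi^{n-1-j}\Big|\\
&\leq2nL^n\sup|w-\psi|.
\end{align*}
Letting $g$ decrease to $\sigma$, we see that \eqref{w sigma} also persists.
\end{proof}

\section{The main estimate}

We keep the notation of the previous section, and write $\tGa\subset Y$ for the strict transform of $\Ga$. The bound $\sE^\Omega_{\pi^*\omega}\leq t^{-1}\sE^\Omega$ follows at once from \eqref{Omega}. For coercivity we need to replace $t^{-1}$ by a constant smaller than $\frac n{n+1}$.

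\begin{prop}\label{key}
There is a constant $c_0$, depending only on $n$, such that for every $(d,r)$-model and all $\vp\in\sH$,
$$
\sE^\Omega_{\pi^*\omega}(\vp)\leq\Big(\frac{n-1}n+c_0r\Big)\sE^\Omega(\vp)+\frac{c_0r}{d}\,\sE^\Omega_{[\tGa]}(\vp)+C.
$$
\end{prop}

\begin{proof}
Choose a smooth form $\omega_0=\omega+\ddc g\geq0$ on $X$ which vanishes near $p$. To construct it, take a local potential of $\omega$ with a strict minimum at $p$, and replace it by its regularized maximum with a constant slightly larger than the minimum value. Put
$$
S=\omega_0\wedge\omega_\sigma.
$$
This is a closed positive current of bidimension $(n-2,n-2)$. The supports of $\omega_0$ and $S$ avoid $p$, so $u$ is admissible for both currents. This is where we use that the centre of $\pi$ is a point. By Lemma \ref{energy}(c) on $Y$, followed by Lemma \ref{energy}(d),
\begin{equation}\label{step0}
\sE^\Omega_{\pi^*\omega}(\vp)\leq\sE^\Omega_{\pi^*\omega_0}(\vp)+C\leq\sE_{\omega_0}(u)+C.
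\end{equation}
Let $v$ and $w$ be given by Proposition \ref{envelopes}.

\emph{Step 1: replacing $u$ by $v$.} Let each of $u_1,\dots,u_{n-1}$ be equal to $u$ or $v$, and consider the positive measure $\nu=\omega_{u_1}\wedge\dots\wedge\omega_{u_{n-1}}\wedge\omega_0$. By Lemma \ref{energy}(a) and \eqref{upper},
\begin{align*}
\langle u,u_1,\dots,u_{n-1}\rangle_{\omega_0}\leq{}&(1-r)\langle v,u_1,\dots,u_{n-1}\rangle_{\omega_0}\\
&+r\Big(\langle0,u_1,\dots,u_{n-1}\rangle_{\omega_0}+\int_X(-\sigma)\,\nu\Big).
\end{align*}
By definition, $\langle0,u_1,\dots,u_{n-1}\rangle_{\omega_0}=\langle u_1,\dots,u_{n-1}\rangle_{\omega\wedge\omega_0}$. Lemma \ref{energy}(c), applied to $\sigma$ and $T=\omega_0$, then shows that the expression in large parentheses equals
$$
\langle u_1,\dots,u_{n-1}\rangle_S+\int_X(-\sigma)\,\omega^{n-1}\wedge\omega_0.
$$
The last integral is a constant. We use this inequality $n$ times, replacing one argument $u$ by $v$ each time. By Lemma \ref{energy}(b), we obtain
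\begin{equation}\label{step1}
\sE_{\omega_0}(u)\leq\sE_{\omega_0}(v)+n2^{n-2}r\big(\sE_S(u)+\sE_S(v)\big)+C.
\end{equation}

\emph{Step 2: the main term.} Since $\sup\vp=0$, Green's formula on $Y$ gives $\int_Y(-\vp)\,\Omega^n\leq C$. By \eqref{Omega} and the integrability of $\rho$, it follows that $\int_X(-u)\,\omega^n\leq C$. Then \eqref{lower} gives
$$
\int_X(-v)\,\omega^n\leq2r\int_X(-w)\,\omega^n+C\leq2r\,\sE(w)+C.
$$
By Lemma \ref{energy}(c) and (e), followed by \eqref{v energy},
\begin{equation}\label{step2}
\begin{aligned}
\sE_{\omega_0}(v)\leq\sE_\omega(v)+C&\leq\frac{n-1}n\,\sE(v)+2r\,\sE(w)+C\\
&\leq\Big(\frac{n-1}n+cr\Big)\sE^\Omega(\vp)+C.
\end{aligned}
\end{equation}

\emph{Step 3: the terms involving $S$.} By \eqref{lower}, $v$ is bounded below by a convex combination of $u$ and $w$. The functional $\sE_S$ is decreasing, convex and non-negative, so
\begin{equation}\label{step3v}
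\sE_S(v)\leq\sE_S(u)+\sE_S(w).
\end{equation}
For $w$, Lemma \ref{energy}(c) and (b) give
$$
\sE_S(w)\leq\sE_{\omega\wedge\omega_\sigma}(w)+C\leq\sE_{\omega_\sigma}(w)+C.
$$
By Lemma \ref{energy}(c) again,
$$
\sE_{\omega_\sigma}(w)=\sE_\omega(w)+\int_X(-\sigma)(\omega_w^n-\omega^n)\leq\sE(w)+\int_X(-\sigma)\,\omega_w^n.
$$
So \eqref{v energy} and \eqref{w sigma} yield
\begin{equation}\label{step3w}
\sE_S(w)\leq c\,\sE^\Omega(\vp)+C.
\end{equation}

For $u$ we return to $Y$. By \eqref{sigma}, the current $S$ corresponds to $\pi^*\omega_0\wedge T$, where $T=\frac1d[\tGa]+\pi^*\gamma$. We use Lemma \ref{energy}(d) and (c), and then \eqref{Omega} and Lemma \ref{energy}(b), to find
$$
\sE_S(u)\leq\sE^\Omega_{\pi^*\omega\wedge T}(\vp)+C\leq t^{-1}\sE^\Omega_{\Omega\wedge T}(\vp)+C\leq t^{-1}\sE^\Omega_T(\vp)+C.
$$
Since $\pi^*\gamma\leq t^{-1}\Omega$, we also have $\sE^\Omega_{\pi^*\gamma}(\vp)\leq t^{-1}\sE^\Omega(\vp)$. The number $t$ depends only on $n$, so
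\begin{equation}\label{step3u}
\sE_S(u)\leq\frac cd\,\sE^\Omega_{[\tGa]}(\vp)+c\,\sE^\Omega(\vp)+C.
\end{equation}
Substituting \eqref{step2}--\eqref{step3u} in \eqref{step1}, and using \eqref{step0}, proves the proposition.
\end{proof}

\section{Proof of the main theorems}

Put $r_0=\min(\frac14,\delta/c_0)$. This number depends only on $n$.

\begin{prop}\label{coercive}
If $(Y,N)$ is a $(d,r)$-model with $r\leq r_0$, then the Mabuchi energy of $\al=\pi^*L-N$ is coercive. More precisely, $\sM\geq3\delta d\,\sE^\Omega-C$ on $\sH$.
\end{prop}

\begin{proof}
All energies in this proof are evaluated at $\vp\in\sH$. Write $[B_Y]=\Theta+\ddc\ell$, where $\Theta$ is a smooth form and $\ell=\log|s_{B_Y}|^2$. Choose $\lambda>0$ such that $\Theta\geq-\lambda\Omega$. Then $\sE^\Omega_\Theta\geq-\lambda\sE^\Omega$. Fix $\epsilon\in(0,\frac12]$ with $\epsilon\lambda\leq\delta d$.

The divisor $B_Y$ is reduced and has normal crossings, so the measure $e^{-(1-\epsilon)\ell}\Omega^n$ has finite mass. By Jensen's inequality, the entropy of $\Omega_\vp^n$ relative to this measure is bounded below. Combining this with Lemma \ref{energy}(c), we get
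\begin{equation}\label{entropy}
\begin{aligned}
\int_Y\log\frac{\Omega_\vp^n}{\Omega^n}\,\Omega_\vp^n&\geq(1-\epsilon)\int_Y(-\ell)\,\Omega_\vp^n-C\\
&\geq(1-\epsilon)\big(\sE^\Omega_{[B_Y]}-\sE^\Omega_\Theta\big)-C\\
&\geq\tfrac12\,\sE^\Omega_{[\tGa]}-\sE^\Omega_\Theta-\delta d\,\sE^\Omega-C.
\end{aligned}
\end{equation}

By (M1), the form $\Theta-\Ric\Omega$ represents $\pi^*(K_X+B)$. By (M2), this class also contains a smooth form which is at most $(1+\delta)d\,\pi^*\omega$. The $\ddc$-lemma and Lemma \ref{energy}(c) therefore give
$$
\sE^\Omega_\Theta-\sE^\Omega_{\Ric\Omega}\leq(1+\delta)d\,\sE^\Omega_{\pi^*\omega}+C.
$$
We insert this, \eqref{entropy} and (M5) in \eqref{mabuchi}, and obtain
$$
\sM\geq\tfrac12\,\sE^\Omega_{[\tGa]}-(1+\delta)d\,\sE^\Omega_{\pi^*\omega}+d\Big(\frac{(1-\delta)n}{n+1}-\delta\Big)\sE^\Omega-C.
$$
Now apply Proposition \ref{key}, with $c_0r\leq\delta$. The coefficient of $\sE^\Omega_{[\tGa]}$ becomes at least $\frac12-(1+\delta)\delta>0$, so this term can be dropped. The coefficient of $d\,\sE^\Omega$ becomes at least
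$$
\frac{(1-\delta)n}{n+1}-\delta-(1+\delta)\Big(\frac{n-1}n+\delta\Big)\geq\frac n{n+1}-\frac{n-1}n-5\delta=3\delta.
$$
In the last step we used $\frac n{n+1}-\frac{n-1}n=\frac1{n(n+1)}=8\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $H_n\in|A|$, so that the number $d_0$ in Proposition \ref{models exist} does not depend on $p$. Let $d\geq d_0$, $r\leq r_0$ and $k>bd/r$. We apply Proposition \ref{models exist}(2), Proposition \ref{coercive} and Theorem \ref{existence}(1). For all small $\eta>0$ and all $\theta\in[\theta_0,\theta_1]$, they give a cscK metric on $Y$ in the class
$$
\al=\pi^*L-N,\qquad N=\theta b\,\mu^*E+\eta F.
$$
It remains to adjust the parameters.

By \eqref{numbers}, if first $\eta\to0$ and then $k\to\infty$, we have $\al^n\to L^n$ and
$$
\kappa(\al)\to\kappa_d(\theta):=\frac{K_X\cdot L^{n-1}+\theta^{n-1}dA^n}{L^n},
$$
uniformly in $\theta$. For large $d$ we have $\theta_1^{n-1}d>\theta_0^{n-1}(d+1)$. Hence the open intervals $(\kappa_d(\theta_0),\kappa_d(\theta_1))$, $d\geq d_0$, cover a half-line $[-s_0/n,\infty)$ with $s_0<0$.

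Given $s\leq s_0$ and $\vep>0$, choose $d$ so that $-s/n$ lies in the corresponding interval, and choose $r\leq r_0$ with $r/d<\vep$. Then take $k$ large and $\eta$ small. By the intermediate value theorem, there is a $\theta$ with $\kappa(\al)=-s/n$. The cscK metric $\Omega_\vp$ in this class has scalar curvature $s$, and $\al^n>L^n-\vep$.

On $X\setminus\{p\}$, this metric agrees with the closed positive current $\omega_u$ in the class $L$, where $u=\vp+\rho$. The function $u$ has a logarithmic pole at $p$. By \eqref{thin} we have $u\geq r\sigma-C$. Since $\Ga$ is smooth, the Lelong number of $\omega_u$ at $p$ is at most $r/d<\vep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbifold}]
Fix $d\geq d_0$ and $k>bd/r_0$. For a sufficiently large prime $q>kb$, there is a positive integer $m$ such that $\theta=q/(mb)$ lies in $[\theta_0,\theta_1]$. By Propositions \ref{models exist}(1) and \ref{coercive}, the Mabuchi energy of $\al_\theta$ on $Y_0$ is coercive. The multiple $m\al_\theta$ is the class of the orbifold line bundle $\pi_0^*L^{\otimes m}\otimes\sO(-qE)$. Since $q$ is prime to $kb$, all isotropy groups act faithfully on its fibres. Theorem \ref{existence}(2) gives the required metric.
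\end{proof}

\begin{proof}[Proof of Corollary \ref{compactification}]
If $Z$ is a curve, we take its normalization. Otherwise, Hironaka's theorem gives a projective manifold $X$ and a birational morphism $X\to Z$, which is an isomorphism over $U$, such that $D=X\setminus U$ is a simple normal crossing divisor. This divisor is non-empty because $U\neq Z$.

Let $p$ be a smooth point of $D$, and let $H_n$ be the component of $D$ through $p$. Choose any ample class on $X$. Proposition \ref{models exist}(2), Proposition \ref{coercive} and Theorem \ref{existence}(1) give a cscK manifold $Y$ and a morphism $\pi:Y\to X$ which is an isomorphism over $X\setminus\{p\}$, and hence over $U$. Near $\pi^{-1}(p)$, the set $\pi^{-1}(D)$ is a union of toric divisors in a toric manifold. Elsewhere it is isomorphic to $D\setminus\{p\}$. So it is a simple normal crossing divisor.
\end{proof}

\end{document}
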